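\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathcal H}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\av[2]{\langle #1\rangle_{#2}}
\allowdisplaybreaks

\begin{document}
\begin{center}
PROOF OF THE P\'OLYA--SZEG\H O CONJECTURE FOR CONVEX POLYGONS
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We show that, for every $n\ge5$, the regular $n$-gon has the smallest first Dirichlet eigenvalue and the largest torsional rigidity among convex $n$-gons of given area, and that it is the only extremal polygon. Together with the classical cases $n=3,4$, this settles both conjectures of P\'olya and Szeg\H o in the convex class. The proof is not computer-assisted.
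\end{abstract}

\section{Introduction}

In 1951, P\'olya and Szeg\H o \cite{PS} conjectured that among all $n$-gonal drums of given area the regular one has the lowest pitch, and that among all rods with an $n$-gonal cross-section of given area the regular one is the hardest to twist. To put this in formulas, let $\lambda_1(P)$ be the first Dirichlet eigenvalue of a polygon $P$. Let $T(P)=\int_Pu$ be its torsional rigidity, where $-\Delta u=1$ in $P$ and $u=0$ on $\partial P$. Write $|P|$ for the area and $R_n$ for a regular $n$-gon. The conjectures say that every $n$-gon satisfies
\begin{equation}\label{ps}
\lambda_1(P)|P|\ge\lambda_1(R_n)|R_n|,\qquad \frac{T(P)}{|P|^2}\le\frac{T(R_n)}{|R_n|^2}.
\end{equation}

\textbf{Known results.} For $n=3,4$ both inequalities follow from Steiner symmetrization \cite{PS,H}. For $n\ge5$ that argument fails, because symmetrization creates new sides. Bogosel and Bucur \cite{BB} studied the local minimality of $R_n$ for $\lambda_1$ by combining analysis with numerical computation. Convex polygons with many sides are treated in the recent preprint \cite{many}. Dahne, G\'omez-Serrano and Pech-Alberich \cite{DGP} gave a computer-assisted proof of one prediction of the conjecture, namely that $\lambda_1(R_n)|R_n|$ decreases in $n$. To our knowledge, \eqref{ps} has remained open even for convex pentagons.

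The regular polygon is known to be extremal for several other functionals. These include the conformal radius (Solynin \cite{S}), the logarithmic capacity (Solynin and Zalgaller \cite{SZ}), the Cheeger constant (Bucur and Fragal\`a \cite{BF}) and, very recently, the first Steklov eigenvalue \cite{CZ,LX}.

Here we prove \eqref{ps} for all convex polygons. We treat the two problems together. Let $\av{\cdot}{\Omega}$ denote the mean over a polygon $\Omega$, and let $B$ be a union of sides of $\Omega$. For $q\in\{1,2\}$ set
\begin{equation}\label{Lam}
\Lambda_q(\Omega,B)=\min\left\{\frac{\int_\Omega|\nabla u|^2}{\av{|u|^q}{\Omega}^{2/q}}:\ u\in H^1(\Omega)\setminus\{0\},\ u=0\text{ on }B\right\}.
\end{equation}
This quantity is invariant under similarities.

\begin{theorem}\label{main}
Let $n\ge5$ and $q\in\{1,2\}$. Every convex polygon $P$ with at most $n$ sides satisfies
\[\Lambda_q(P,\partial P)\ge\Lambda_q(R_n,\partial R_n).\]
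Equality holds only if $P$ is a regular $n$-gon.
\end{theorem}

Since $\Lambda_2(P,\partial P)=\lambda_1(P)|P|$ and $\Lambda_1(P,\partial P)=|P|^2/T(P)$, these are the inequalities \eqref{ps}. Taking $P=R_{n-1}$ also recovers the monotonicity theorem of \cite{DGP}, the step from the triangle to the square being explicit. Our partition argument needs convexity, and we do not prove \eqref{ps} for nonconvex polygons.

The key step resembles Bezrukov's proof of Chui's conjecture \cite{B}. He slices an area integral involving a sum of Cauchy kernels into circles. On each circle he finds a sharp bound that does not depend on the positions of the poles, and one configuration attains all these bounds at once. We work with the Jacobian of a Schwarz--Christoffel map, whose logarithmic derivative is a sum of Cauchy kernels. Our slices are lines, the estimates on them are different from his, and the extremal configuration is a single pole.

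\section{Proof overview}

We cut $P$ into convex cells, one for each side, and impose the Dirichlet condition only on that side. A topological lemma lets us balance the cuts so that $\Lambda_q(P,\partial P)$ is at least the sum of the values of $\Lambda_q$ for the cells. Balanced convex partitions go back to Payne and Weinberger \cite{PW}.

In Section~\ref{lines} we show that the isosceles triangle is the best cell with a given sum of base angles. In Section~\ref{angle} we show that the value for this triangle, as a function of its angle, lies above the relevant tangent line. Section~\ref{end} constructs the partition and adds up the estimates. A reduction to isosceles triangles followed by convexity in the angle is also the outline of \cite{S,SZ}, where the triangles are handled by explicit formulas for reduced moduli.

\section{Comparison on lines}\label{lines}

\textbf{Terminology.} A \emph{cell} is a convex polygon $C$ with a distinguished side $B$, its \emph{base}. Its \emph{half-angle} is the number $\theta<\pi/2$ such that the two angles at the ends of $B$ add up to $\pi-2\theta$. For $0<\theta<\pi/2$, let $\ell_q(\theta)$ be the value of \eqref{Lam} for the right triangle
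\[0<x<1,\quad 0<y<x\tan\theta,\]
with $B$ the side $x=1$. The minimizer in \eqref{Lam} is unique up to a constant factor and can be taken positive, so it has all the symmetries of $(\Omega,B)$. Hence an isosceles triangle of half-angle $\theta$ has $\Lambda_q=2\ell_q(\theta)$, and
\begin{equation}\label{reg}
\Lambda_q(R_n,\partial R_n)=2n\,\ell_q(\pi/n).
\end{equation}

The \emph{concentration} of a positive integrable function $F$ on $\R$ is
\[\kappa(F,t)=\sup_{|E|=2t}\ \int_EF\Big/\int_\R F .\]
An upper bound for $\kappa(\cdot,t)$ is preserved by translations and by positive mixtures. Let $F^\#$ denote the symmetric decreasing rearrangement. If $F^\#/G^\#$ is nondecreasing on $(0,\infty)$, then $\kappa(F,t)\le\kappa(G,t)$, by Chebyshev's inequality for monotone functions.

Fix distinct real numbers $\xi_1,\dots,\xi_N$, weights $\gamma_k>0$ with sum $s\in(0,1)$, and $b\in(-s,s)$. On the strip $\Sigma=\{\xi+i\eta:0<\eta<\pi\}$ define
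\begin{equation}\label{W}
W(\xi,\eta)=e^{b\xi}\prod_{k=1}^N\bigl(\cosh(\xi-\xi_k)-\cos\eta\bigr)^{-\gamma_k}.
\end{equation}
We compare it with
\[W_0(\xi,\eta)=V_{\cos\eta}(\xi),\qquad V_c(\xi)=(\cosh\xi-c)^{-s},\quad -1<c<1 .\]
For $c'<c$ the ratio $V_{c'}/V_c$ is strictly increasing in $|\xi|$. Therefore
\begin{equation}\label{mono}
\kappa(V_c,t)\ \text{ is strictly increasing in $c$ for each }t>0.
\end{equation}

\begin{lemma}\label{slice}
For all $\eta\in(0,\pi)$ and $t>0$ we have $\kappa(W(\cdot,\eta),t)\le\kappa(V_{\cos\eta},t)$.
\end{lemma}

\begin{proof}
Put $c=\cos\eta$ and $F=W(\cdot,\eta)$.

Suppose first that $c\le0$. The function $g(x)=\sinh x/(\cosh x-c)$ is then strictly increasing, so $F$ is strictly log-concave. With $X=\cosh x$ and $Y=\cosh t$, we have
\[g(x+t)-g(x-t)=\frac{2(Y-cX)\sinh t}{D},\qquad D=X^2+Y^2-2cXY+c^2-1,\]
and
\[D-(Y-c)(Y-cX)=(X-1)(X+1-cY-c^2)\ge0 .\]
Thus $g(x+t)-g(x-t)\le2g(t)$ for all $x$.

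The set $\{F>F^\#(t)\}$ is an interval $(m-t,m+t)$. Let $p_\pm>0$ be the values of $|(\log F)'|$ at its ends. Differentiating the length of this interval with respect to the level gives
\begin{align*}
-(\log F^\#)'(t)&=\frac2{1/p_++1/p_-}\le\frac{p_++p_-}2\\
&=\frac12\sum_k\gamma_k\bigl(g(m-\xi_k+t)-g(m-\xi_k-t)\bigr)\le sg(t).
\end{align*}
Since $sg=-(\log V_c)'$, the ratio $F^\#/V_c$ is nondecreasing, and the claim follows.

Now suppose that $c>0$. We begin by showing that, for every $c'\in(0,1)$,
\begin{equation}\label{tilt}
\kappa(e^{b\xi}V_{c'},t)\le\kappa(V_{c'},t).
\end{equation}
Write $c'=\cos\omega$. The product
\[\cosh\xi-\cos\omega=(1-\cos\omega)\prod_{k\in\mathbb Z}\Bigl(1+\frac{\xi^2}{(\omega+2\pi k)^2}\Bigr)\]
shows that $V_{c'}(\sqrt x)$ is completely monotone. By Bernstein's theorem, $V_{c'}=\int G_\tau\,d\rho(\tau)$, where $\rho\ge0$ and $G_\tau$ is the centered Gaussian density of variance $\tau$. As $e^{b\xi}G_\tau(\xi)=e^{b^2\tau/2}G_\tau(\xi-b\tau)$, we get
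\[\kappa(e^{b\xi}V_{c'},t)\le\frac{\int\kappa(G_\tau,t)e^{b^2\tau/2}d\rho}{\int e^{b^2\tau/2}d\rho}\le\frac{\int\kappa(G_\tau,t)\,d\rho}{\int d\rho}=\kappa(V_{c'},t).\]
The second step is Chebyshev's inequality, since $\kappa(G_\tau,t)$ decreases in $\tau$. This proves \eqref{tilt}.

Next we use the Dirichlet average formula \cite{C}. If $(u_1,\dots,u_N)$ has the Dirichlet distribution with parameters $\gamma_k$ on the simplex $\{u_k\ge0,\ \sum u_k=1\}$, then
\[\prod a_k^{-\gamma_k}=\mathbb E\Bigl(\sum u_ka_k\Bigr)^{-s}\qquad\text{for all }a_k>0.\]
For fixed $(u_k)$ we can write $\sum u_k\cosh(\xi-\xi_k)=A\cosh(\xi-y)$, and $A\ge1$ because the left side is always at least $1$. Hence $F$ is a positive mixture of translates of the functions $e^{b\xi}V_{c/A}$, where $0<c/A\le c$. The claim follows from \eqref{tilt} and \eqref{mono}.
\end{proof}

The next lemma compares the total masses of the lines. Put $M(\eta)=\int W\,d\xi$ and $M_0(\eta)=\int W_0\,d\xi$.

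\begin{lemma}\label{mass}
The ratio $M/M_0$ is strictly increasing on $(0,\pi)$, unless $N=1$ and $b=0$, in which case it is constant.
\end{lemma}

\begin{proof}
Consider the sum of periodic Cauchy kernels
\[H=\sum_k\gamma_kK_k,\qquad K_k=\coth\frac{\xi+i\eta-\xi_k}2=\frac{\sinh(\xi-\xi_k)-i\sin\eta}{\cosh(\xi-\xi_k)-\cos\eta}.\]
On a horizontal line all the kernels take values in the same circle, wherever their poles are:
\[|K_k|^2=1-2\cot\eta\,\Im K_k .\]
By convexity, $|H|^2\le s^2-2s\cot\eta\,\Im H$, with strict inequality if $N\ge2$.

We have $W_\xi=(b-\Re H)W$ and $W_\eta=(\Im H)W$, and $\log W$ is harmonic. Hence
\[\Delta W=|H-b|^2W\le(s^2-b^2)W-2s\cot\eta\,W_\eta+2bW_\xi .\]
All terms decay exponentially in $\xi$, so integration gives
\[M''+2s\cot\eta\,M'\le s^2M .\]
This is an equality if $N=1$ and $b=0$, and in particular for $M_0$. Otherwise it is strict, and then $(\sin\eta)^{2s}(M'M_0-MM_0')$ is strictly decreasing. This function tends to $0$ as $\eta\to\pi$, so it is positive.
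\end{proof}

\begin{theorem}\label{cell}
Let $C$ be a cell with base $B$ and half-angle $\theta>0$. Then
\[\Lambda_q(C,B)\ge2\ell_q(\theta),\]
with equality only if $C$ is an isosceles triangle with base $B$.
\end{theorem}

\begin{proof}
Let $\pi\beta_1,\pi\beta_2$ be the base angles, and let $\pi\gamma_k$ be the exterior angles at the other vertices. Then $s=\sum\gamma_k=\beta_1+\beta_2=1-2\theta/\pi$. Map $\Sigma$ conformally onto $C$ by a function $f$ taking the line $\eta=\pi$ to $B$. By the Schwarz--Christoffel formula,
\[f'(\zeta)=\mathrm{const}\cdot e^{\beta_1\zeta}\prod_k(e^\zeta-e^{\xi_k})^{-\gamma_k}.\]
Thus $|f'|^2$ is a constant multiple of \eqref{W} with $b=\beta_1-\beta_2$. The isosceles triangle corresponds to $N=1$, $b=0$, that is, to $W_0$. Assume that $C$ is not this triangle.

Let $u>0$ be the minimizer for $C$, and put $U=u\circ f$. This function has the same Dirichlet integral as $u$ and vanishes on $\eta=\pi$, so $U\in H^1(\Sigma)$. Extend it evenly in $\eta$, and by zero for $|\eta|>\pi$. Steiner symmetrization in $\eta$ gives a function $U_1$, and Steiner symmetrization of $U_1$ in $\xi$ gives a function $U_2$. Neither step increases the Dirichlet integral \cite{PS,H}, and $U_2$ vanishes for $|\eta|\ge\pi$.

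Let $2t_h(\eta)$ be the measure of $\{\xi:U_1(\xi,\eta)^q>h\}$, which is nonincreasing in $\eta\in(0,\pi)$. Put
\[\psi(\eta)=\int_0^\infty\kappa\bigl(V_{\cos\eta},t_h(\eta)\bigr)\,dh=\frac1{M_0(\eta)}\int U_2^qW_0\,d\xi .\]
By \eqref{mono}, $\psi$ is nonincreasing, and strictly decreasing where it is positive. Since $W$ decreases in $\eta$, the Hardy--Littlewood inequality and Lemma~\ref{slice} give
\[\int_\Sigma U^qW\le\int_\Sigma U_1^qW\le\int_0^\pi M\psi\,d\eta .\]
By Lemma~\ref{mass} and Chebyshev's inequality,
\[\av{u^q}{C}\le\frac{\int M\psi\,d\eta}{\int M\,d\eta}<\frac{\int M_0\psi\,d\eta}{\int M_0\,d\eta}=\frac{\int_\Sigma U_2^qW_0}{\int_\Sigma W_0}.\]
So the conformal transplant of $U_2$ to the isosceles triangle has a strictly smaller quotient \eqref{Lam} than $u$.
\end{proof}

\section{Convexity in the angle}\label{angle}

We move all the right triangles to the fixed triangle $\{0<y<x<1\}$, over which all integrals and norms of functions in this section are taken. Let $\HH$ be the space of real $H^1$ functions on it that vanish on $x=1$. Put $t=\tan\theta$, $\sigma=t^2$, and
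\[Y(u)=\int u_y^2,\qquad A_\sigma(u)=\int u_x^2+\frac{Y(u)}\sigma,\qquad \lambda(\sigma)=\min_{u\in\HH\setminus\{0\}}\frac{A_\sigma(u)}{\|u\|_q^2}.\]
Then $\ell_q=2^{-2/q}h$, where $h(\theta)=t\lambda(t^2)$. Differentiation gives
\begin{equation}\label{crit}
\begin{gathered}
h'=(1+\sigma)(\lambda+2\sigma\lambda'),\qquad h''=2t(1+\sigma)J,\\
J=\lambda+(3+5\sigma)\lambda'+2\sigma(1+\sigma)\lambda''.
\end{gathered}
\end{equation}
The following lemma will express $J$ through the moments of a measure.

\begin{lemma}\label{spec}
Let $Q$ be the squared norm of a real Hilbert space, $Y\ge0$ a bounded quadratic form, and $L$ a linear functional with $L^2\le\beta Y$. Fix $\sigma>0$. Let $v$ maximize $2L-Q$, with maximal value $S=Q(v)$. There is a measure $\nu$ on $(0,\infty)$, of mass at most $1$, such that
\begin{equation}\label{mom}
S=\beta\sigma\int z\,d\nu,\qquad Y(v)=\beta\sigma^2\int z^2d\nu,\qquad \|Y(v,\cdot)\|_*^2=\beta\sigma^3\int z^3d\nu,
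\end{equation}
where $\|\cdot\|_*$ is the dual norm. Moreover, if $\tilde Q=Q+(1/\tilde\sigma-1/\sigma)Y$ is coercive, then
\begin{equation}\label{other}
\max(2L-\tilde Q)=\beta\int w\,d\nu,\qquad w=\frac{\sigma z}{1-z+z\sigma/\tilde\sigma},
\end{equation}
and the denominator of $w$ is positive $\nu$-almost everywhere.
\end{lemma}

\begin{proof}
Let $\rho$ be the spectral measure of $v$ for the operator representing $Y/\sigma$. Whenever $Q+\varepsilon Y$ is coercive, $1+\varepsilon\sigma z>0$ on the spectrum and
\[\max(2L-Q-\varepsilon Y)=\int\frac{d\rho(z)}{1+\varepsilon\sigma z}.\]
For $\varepsilon>0$ the left side is at most $\beta/\varepsilon$. Multiplying by $\varepsilon$ and letting $\varepsilon\to\infty$ gives $\int z^{-1}d\rho\le\beta\sigma$. The measure $d\nu=d\rho/(\beta\sigma z)$ has all the stated properties.
\end{proof}

We will apply Jensen's inequality to concave functions of $w$ that vanish at $0$. This is legitimate for $\nu$, because the missing mass can be placed at $w=0$.

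\begin{lemma}\label{tors}
For $q=1$ we have $h''>0$ on $(0,\pi/2)$.
\end{lemma}

\begin{proof}
Here $1/\lambda=\tau(\sigma):=\max_\HH(2\int u-A_\sigma(u))$. Integration by parts gives
\[\int u=-\frac12\int(xu_x+yu_y)=-\int(x-y)u_x,\qquad u\in\HH .\]
The last expression shows that $\tau\le\int(x-y)^2=1/12$ for all $\sigma$. Substituting $u=(1-x^2)/4+v$ and using the middle one, we get
\[\tau=\frac1{16}+\max_\HH(2L-A_\sigma),\qquad L(v)=-\frac12\int yv_y .\]
Lemma~\ref{spec} applies with $Q=A_\sigma$ and $\beta=1/48$, and $\nu$ is carried by $(0,1]$. By \eqref{other}, $\tau(\tilde\sigma)=\beta(3+\int w\,d\nu)$. Since $\tau\le4\beta$, letting $\tilde\sigma\to\infty$ gives
\[\int w_\infty\,d\nu\le1,\qquad w_\infty=\frac{\sigma z}{1-z}.\]
Differentiating at $\tilde\sigma=\sigma$ gives $\tau'=\beta\int z^2d\nu$ and $\sigma\tau''=-2\beta\int z^2(1-z)\,d\nu$. As $\lambda''\ge-\tau''/\tau^2$, we obtain
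\[\frac{\tau^2J}\beta\ge3-\int z\bigl[(4z^2-z)+\sigma(4z^2+z-1)\bigr]d\nu .\]
For $0\le z\le1$,
\begin{align*}
3-(4z^2-z)(2-z)&=(1-z)(3+5z-4z^2)\ge0,\\
4-(4z^2+z-1)(2-z)&=(1-z)(6+3z-4z^2)\ge0 .
\end{align*}
So the integrand is at most $(3+4\sigma)z/(2-z)=(3+4\sigma)w_\infty/(w_\infty+2\sigma)$. By Jensen's inequality, the integral is at most $(3+4\sigma)/(1+2\sigma)<3$.
\end{proof}

For $q=2$ we need two explicit spectra. By reflection, the eigenfunctions of $A_1$ and $A_3$ correspond to the fully symmetric Dirichlet eigenfunctions of the square and of the equilateral triangle of inradius $1$. By separation of variables and Lam\'e's formulas \cite{M}, the two lowest eigenvalues are
\begin{equation}\label{exact}
\frac{\pi^2}2,\ \frac{5\pi^2}2\quad\text{for }\sigma=1,\qquad\qquad \frac{4\pi^2}9,\ \frac{16\pi^2}9\quad\text{for }\sigma=3 .
\end{equation}
Let $j$ be the first positive zero of the Bessel function $J_0$, so that $j^2=5.7831\ldots$

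\begin{lemma}\label{eig}
For $q=2$ we have $h''>0$ on $(0,\pi/4]$.
\end{lemma}

\begin{proof}
Fix $0<\sigma\le1$, and write $\lambda=\lambda(\sigma)$ and $\|\cdot\|=\|\cdot\|_2$.

\emph{Reduction to Lemma~\ref{spec}.} Let $\varphi$ be the positive multiple of $J_0(jx)$ with $\|\varphi\|=1$. Then $A_\sigma(\varphi)=j^2$, so $\lambda\le j^2$. The vector field $\varphi'(x)(1,y/x)$ has divergence $-j^2\varphi$ and is tangent to the sides $y=0$ and $y=x$. Let $\HH_0=\{v\in\HH:\int v\varphi=0\}$. For $v\in\HH_0$ it follows that
\[-A_\sigma(\varphi,v)=L(v):=\int\frac yx\,\varphi'v_y,\qquad L^2\le\beta Y,\quad\beta=\frac{j^2}3=1.9277\ldots\]
The values of a form at two orthonormal vectors add up to at least the sum of its two lowest eigenvalues. So \eqref{exact} gives, on $\HH_0$,
\begin{equation}\label{gap}
A_\sigma-\lambda\ge A_1-j^2\ge3\pi^2-2j^2>18,\qquad A_3-j^2\ge\frac{20\pi^2}9-2j^2>10 .
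\end{equation}
The first eigenfunction is positive, so it can be normalized as $u=\varphi+v$ with $v\in\HH_0$. It minimizes $A_\sigma-\lambda$ on $\varphi+\HH_0$, with minimal value $0$. Hence $v$ maximizes $2L-Q$ on $\HH_0$, where $Q=A_\sigma-\lambda$, and
\[S=j^2-\lambda,\qquad \|u\|^2=1+\|v\|^2\le1+S/18 .\]
Let $\nu$ be the measure given by Lemma~\ref{spec}.

\emph{A constraint on $\nu$.} In the same way, $\max_{\HH_0}(2L-(A_3-\lambda(3)))=j^2-\lambda(3)<1.4$. By \eqref{gap}, $A_3-\lambda(3)\le1.14\,(A_3-\lambda)$ on $\HH_0$. Since $1.14\cdot1.4<5\beta/6$, formula \eqref{other} with $\tilde\sigma=3$ gives
\begin{equation}\label{con}
\int w\,d\nu\le\frac56,\qquad\text{where}\quad \frac1z=1-\frac\sigma3+\frac\sigma w,\quad w>0 .
\end{equation}
As $z$ is an increasing concave function of $w$, Jensen's inequality gives $S\le\beta\sigma/(1+13\sigma/15)$. Thus $(1+\sigma)S\le2.1\sigma$ and $S\le1.05$, so that
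\begin{equation}\label{small}
4(1+\sigma)\Bigl(1+\frac S{18}\Bigr)^2=4+4\sigma+\frac49(1+\sigma)S\Bigl(1+\frac S{36}\Bigr)\le4+5\sigma .
\end{equation}

\emph{Derivatives of $\lambda$.} The eigenvalue is simple, so $\lambda$ and $u$ depend analytically on $1/\sigma$. Let a dot denote differentiation in this variable, and put $G(f)=Y(u,f)-\dot\lambda\int uf$. Differentiating the eigenvalue equation gives $Q(\dot u,\cdot)=-G$ on $\HH$, with $\dot u\in\HH_0$. In particular $G(u)=0$. This identity and its derivative read
\[\dot\lambda\|u\|^2=Y(v),\qquad \ddot\lambda\|u\|^2=2G(\dot u)=-2\|G\|_*^2,\]
where the dual norm is that of $(\HH_0,Q)$. On $\HH_0$ we have $G(f)=Y(v,f)-\dot\lambda\int vf$. Also $0\le\dot\lambda\le Y(v)\le\sqrt S\,\|Y(v,\cdot)\|_*$, and by \eqref{gap} the functional $f\mapsto\int vf$ has norm at most $\sqrt S/18$. Hence $\|G\|_*\le(1+S/18)\|Y(v,\cdot)\|_*$. Returning to the variable $\sigma$ and using \eqref{mom}, we find
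\begin{equation}\label{der}
\begin{aligned}
\|u\|^2\lambda'&=-\beta\int z^2d\nu,\\
\|u\|^2\sigma\lambda''&\ge2\beta\int z^2d\nu-2\beta\Bigl(1+\frac S{18}\Bigr)^2\int z^3d\nu .
\end{aligned}
\end{equation}
Moreover, $\|u\|^2\lambda\ge\lambda=\beta(3-\sigma\int z\,d\nu)$. With \eqref{small}, these relations give
\begin{equation}\label{J}
\frac{\|u\|^2J}\beta\ge3-\int z\,p(z)\,d\nu,\qquad p(z)=\sigma-(1-\sigma)z+(4+5\sigma)z^2 .
\end{equation}

\emph{Conclusion.} Put $d=z-1$. By \eqref{con}, $d<\sigma/(3-\sigma)$, and so $z<3/2$. Direct expansion shows that
\[p(z)(3-2z)=3+7\sigma+(1-3\sigma)d-d^2\bigl[(4+5\sigma)(1+2z)-2(1-\sigma)\bigr].\]
The bracket is at least $2+7\sigma\ge9\sigma$. If $d\ge0$, then $(1-3\sigma)d\le\sigma/3$. If $d<0$, the terms containing $d$ add up to at most $2\sigma|d|-9\sigma d^2\le\sigma/9$. In both cases
\[z\,p(z)\le\Bigl(3+\frac{22}3\sigma\Bigr)\frac z{3-2z}=\Bigl(3+\frac{22}3\sigma\Bigr)\frac w{(1-\sigma)w+3\sigma}.\]
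By \eqref{con} and Jensen's inequality,
\[\int z\,p(z)\,d\nu\le\frac{3+22\sigma/3}{1+13\sigma/5}<3 .\]
Now \eqref{J} gives $J>0$.
\end{proof}

\begin{theorem}\label{tangent}
Let $n\ge5$ and $q\in\{1,2\}$, and let $a$ be the affine function tangent to $\ell_q$ at $\pi/n$. Then $a(\theta)<\ell_q(\theta)$ for all $\theta\in(0,\pi/2)$ other than $\pi/n$, and $a(\theta)<0$ for $\theta\le0$.
\end{theorem}

\begin{proof}
Since $\lambda$ is bounded, $h(0+)=0$. Strict convexity on $(0,\pi/4]$ then gives $a(0)<0<a(\pi/n)$, which proves the last assertion. By Lemmas~\ref{tors} and~\ref{eig}, it remains to consider $q=2$ and $\theta\ge\pi/4$. In this range the tangent at $\pi/n$ does not exceed the tangent at $\pi/5$, so we may take $n=5$.

A simply connected domain with conformal radius $r$ at some point has $\lambda_1\le j^2/r^2$ \cite{PS}. The regular pentagon is the image of the unit disk under a multiple of $\int_0^z(1-\zeta^5)^{-2/5}d\zeta$. If its inradius is $1$, then at the center
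\[r=\frac{\Gamma(4/5)}{\Gamma(6/5)\Gamma(3/5)\cos(\pi/5)}=1.0524\ldots\]
So at $\sigma=\tan^2(\pi/5)=0.5278\ldots$ we have $\lambda<5.222$ and $S>0.56$. By \eqref{der}, \eqref{mom} and the Cauchy--Schwarz inequality,
\[-\sigma\lambda'\ge\frac{S^2}{\beta\sigma(1+S/18)}>0.298 .\]
Hence $h(\pi/5)<3.795$ and, by \eqref{crit}, $h'(\pi/5)<7.07$. It suffices to show that
\[h(\theta)>h_0(\theta):=3.795+7.07(\theta-\pi/5)\qquad\text{for }\pi/4\le\theta<\pi/2 .\]

As a minimum of affine functions, $\lambda$ is concave in $1/\sigma$. The one-dimensional Poincar\'e inequality on horizontal segments gives $\lambda\ge\pi^2/4$. We interpolate linearly in $1/\sigma$ between this bound at $1/\sigma=0$ and the values \eqref{exact}.

For $1\le t\le\sqrt3$ we get $h\ge\frac{\pi^2}{12}(5t+1/t)$, while $\theta\le\pi/4+(t-1)/2$ gives $h_0\le1.371+3.535t$. Therefore
\[h-h_0\ge0.577t+0.822/t-1.371\ge2\sqrt{0.577\cdot0.822}-1.371>0 .\]
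For $t\ge\sqrt3$ we get $h\ge\frac{\pi^2}{12}(3t+7/t)$, while $\theta\le\pi/3+(t-\sqrt3)/4$ gives $h_0\le3.7+1.77t$. Therefore
\[h-h_0\ge0.697t+5.757/t-3.7\ge2\sqrt{0.697\cdot5.757}-3.7>0 .\qedhere\]
\end{proof}

\section{Proof of Theorem 1}\label{end}

Let $P$ be an open convex polygon with sides $B_1,\dots,B_m$, where $m\le n$. Let $u>0$ be the minimizer in \eqref{Lam} with $B=\partial P$, and put $\mu=\Lambda_q(P,\partial P)/|P|$. Then
\begin{equation}\label{mu}
\av{|\nabla u|^2}{P}=\mu\av{u^q}{P}^{2/q}.
\end{equation}

Let $d_k(x)$ be the distance from $x\in P$ to the line containing $B_k$. For $v$ in the simplex $\mathcal S=\{v\in\R^m:v_k\ge0,\ \sum v_k=1\}$ and for each $k$ with $v_k>0$, define
\[C_k(v)=\{x\in P:\ v_id_k(x)\le v_kd_i(x)\text{ for all }i\}.\]
Up to their boundaries, these sets are convex polygons that tile $P$, and $B_k$ is a side of $C_k(v)$. For $i\ne k$ the affine function $v_id_k-v_kd_i$ is not identically zero. Hence the indicator of $C_k(v)$ depends continuously on $v$ in $L^1$ as long as $v_k>0$. Put
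\[F_k=\Bigl\{v\in\mathcal S:\ v_k>0,\ \ \av{|\nabla u|^2}{C_k(v)}\le\mu\av{u^q}{C_k(v)}^{2/q}\Bigr\}.\]

These sets cover $\mathcal S$. Otherwise the reverse strict inequality would hold in every cell of some partition. Averaging over the cells and using the convexity of $x^{2/q}$ would contradict \eqref{mu}.

They are also closed. Indeed, on a bounded convex planar domain the first eigenfunction is log-concave \cite{BL}, and the torsion function has a concave square root \cite{ML}. In both cases $\log u$ is concave, so
\[\frac{|\nabla u(x)|}{u(x)}\ge\frac1{\operatorname{diam}P}\log\frac{\max u}{u(x)} .\]
Thus $|\nabla u|^2>\mu u^2$ within some fixed distance of $\partial P$. Some $v_i$ is at least $1/m$, so $d_k\le mv_k\operatorname{diam}P$ on $C_k(v)$. Consequently there is $\delta>0$ such that $0<v_k<\delta$ implies
\[\av{|\nabla u|^2}{C_k(v)}>\mu\av{u^2}{C_k(v)}\ge\mu\av{u^q}{C_k(v)}^{2/q}.\]
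So $F_k\subset\{v_k\ge\delta\}$, and $F_k$ is closed by continuity.

The Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} says that closed sets $F_1,\dots,F_m\subset\mathcal S$ have a common point if every $v\in\mathcal S$ belongs to some $F_k$ with $v_k>0$. Fix such a common point. It gives a partition into $m$ cells $C_k$. Using $u$ as a test function in each of them, we obtain
\begin{equation}\label{bal}
\Lambda_q(C_k,B_k)\le\mu|C_k|,\qquad k=1,\dots,m .
\end{equation}

Let $\theta_k$ be the half-angle of $C_k$. Near a vertex of $P$ only the cells of the two adjacent sides are present. So the base angles of all the cells add up to $(m-2)\pi$, which means that $\sum\theta_k=\pi$. By Theorems~\ref{cell} and~\ref{tangent}, $\Lambda_q(C_k,B_k)\ge2a(\theta_k)$. This holds also when $\theta_k\le0$, since $a(\theta_k)$ is then negative. Summing \eqref{bal} and using $a(0)<0$, we get
\[\Lambda_q(P,\partial P)\ge2\sum_{k=1}^ma(\theta_k)=2\bigl(m\,a(0)+\pi a'\bigr)\ge2\bigl(n\,a(0)+\pi a'\bigr)=2n\,\ell_q(\pi/n).\]
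By \eqref{reg}, this is the required inequality.

If equality holds, then $m=n$, every $\theta_k$ equals $\pi/n$, and every $C_k$ is an isosceles triangle with base $B_k$. Equality in \eqref{bal} shows that these similar triangles have equal areas. So $P$ has equal sides and equal angles, and Theorem~\ref{main} is proved.

\begin{thebibliography}{99}
\bibitem{B} E. Bezrukov, \emph{Proof of the generalized Chui conjecture}, arXiv:2609.03134 (2026).
\bibitem{BB} B. Bogosel, D. Bucur, \emph{On the polygonal Faber--Krahn inequality}, J. \'Ec. polytech. Math. 11 (2024), 19--105.
\bibitem{BL} H. J. Brascamp, E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.
\bibitem{BF} D. Bucur, I. Fragal\`a, \emph{A Faber--Krahn inequality for the Cheeger constant of $N$-gons}, J. Geom. Anal. 26 (2016), 88--117.
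\bibitem{C} B. C. Carlson, \emph{Special Functions of Applied Mathematics}, Academic Press, 1977.
\bibitem{CZ} Z. Cheng, Y. Zhang, \emph{The polygonal Weinstock inequality and quantitative stability}, arXiv:2611.32028 (2026).
\bibitem{DGP} J. Dahne, J. G\'omez-Serrano, J. Pech-Alberich, \emph{Monotonicity of the first Dirichlet eigenvalue of regular polygons}, arXiv:2601.16285 (2026).
\bibitem{H} A. Henrot, \emph{Extremum Problems for Eigenvalues of Elliptic Operators}, Birkh\"auser, 2006.
\bibitem{KKM} B. Knaster, C. Kuratowski, S. Mazurkiewicz, \emph{Ein Beweis des Fixpunktsatzes f\"ur $n$-dimensionale Simplexe}, Fund. Math. 14 (1929), 132--137.
\bibitem{LX} S. Luo, B. Xie, \emph{The regular polygon maximizes the first positive Steklov eigenvalue among simple polygons at fixed area}, arXiv:2611.33253 (2026).
\bibitem{ML} L. G. Makar-Limanov, \emph{Solution of Dirichlet's problem for the equation $\Delta u=-1$ in a convex region}, Math. Notes 9 (1971), 52--53.
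\bibitem{M} B. J. McCartin, \emph{Eigenstructure of the equilateral triangle, Part I: The Dirichlet problem}, SIAM Rev. 45 (2003), 267--287.
\bibitem{PW} L. E. Payne, H. F. Weinberger, \emph{An optimal Poincar\'e inequality for convex domains}, Arch. Rational Mech. Anal. 5 (1960), 286--292.
\bibitem{PS} G. P\'olya, G. Szeg\H o, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.
\bibitem{S} A. Yu. Solynin, \emph{Isoperimetric inequalities for polygons and dissymmetrization}, Algebra i Analiz 4 (1992), no. 2, 210--234.
\bibitem{SZ} A. Yu. Solynin, V. A. Zalgaller, \emph{An isoperimetric inequality for logarithmic capacity of polygons}, Ann. of Math. 159 (2004), 277--303.
\bibitem{many} \emph{The P\'olya--Szeg\H o conjecture for convex polygons with many sides}, preprint, arXiv:2609.18500 (2026).
\end{thebibliography}
\end{document}
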